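\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alem}{Lemma}[section]
\newtheorem{athm}[alem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
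\newcommand{\GG}{\mathbb G}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Splittings and liftings]{Splittings and liftings: log smooth
Frobenius split varieties over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth projective Frobenius split varieties are expected to lift to
characteristic zero. We prove this in dimension less than the
characteristic whenever the divisor of some splitting has simple normal
crossing support. The lifting is projective, is defined over the Witt
vectors, and carries a lifting of any prescribed simple normal crossing
divisor containing that support. We assume nothing about ordinarity,
torsion in crystalline cohomology, Hodge numbers, or the positivity of the
anticanonical class. In particular, in this range of dimensions every log
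smooth projective Calabi--Yau pair with a zero-dimensional stratum lifts.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A Frobenius split variety always lifts modulo $p^2$ (see \cite{zd}), and it
is expected that a smooth projective one lifts to characteristic zero; see
\cite{az} and the introduction of \cite{bbkw}. This is known for surfaces
\cite{bbkw}. In higher dimension the known results lie at two extremes: the
Fano case, where a vanishing theorem kills the obstruction space, and the
case of trivial canonical bundle, under further cohomological hypotheses.
A splitting has a divisor, which makes the variety into a Calabi--Yau pair
with fractional boundary. We solve the lifting problem whenever this pair
is log smooth and its dimension is less than $p$.

\subsection{Statements}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$,
$W$ is its ring of Witt vectors, and $W_l=W/p^l$. We abbreviate ``simple
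normal crossing'' to snc. If $X$ is a smooth variety and $D=\sum_j D_j$ is
an snc divisor, a {\bf lifting} of $(X,D)$ over $W_l$ or $W$ is a smooth
scheme over that ring, with a relative snc divisor, reducing to $(X,D)$
component by component. Splittings and their divisors are recalled in
\S\ref{review}.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of dimension $n<p$ over $k$, and let
$D$ be an snc divisor on $X$. Suppose that $X$ has a splitting $\sigma$
such that the support of $\divi\sigma$ is contained in $D$. Then $(X,D)$
has a projective lifting over $W$. It can be chosen so that any prescribed
finite set of line bundles on $X$ lifts as well.
\end{thm}

Note that $D$ may have components on which $\sigma$ does not vanish. This
extra generality is what produces the lifted polarization. The theorem has
the following consequences.

\begin{thm}\label{main-cases}
Let $X$ be a smooth projective variety of dimension $n<p$ over $k$.
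\begin{enumerate}
\item Suppose that $D$ is an snc divisor with $K_X+D\sim 0$, and that
Frobenius is non-zero on $H^{\dim Z}(Z,\cO_Z)$ for some minimal stratum $Z$
of $(X,D)$. Then $(X,D)$ has a projective lifting over $W$. The hypothesis
on Frobenius is automatic if $Z$ is a point.
\item Suppose that $X$ is Frobenius split, and that for some $e\geq 1$ the
system $|(1-p^e)K_X|$ has a smooth, possibly empty, member. Then $X$ has a
smooth projective lifting over $W$.
\item Suppose that $X$ has a splitting whose divisor has snc support, and
that $f:X\to Y$ is a morphism to a projective variety with
$f_*\cO_X=\cO_Y$ and $R^1f_*\cO_X=0$. Then $Y$ has a flat projective
lifting over $W$.
\end{enumerate}
\end{thm}

We do not prove that deformations are unobstructed. Rather, we choose
liftings for which the obstruction can be shown to vanish. A root of the
splitting is a logarithmic volume form $\omega$ with values in a line
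bundle with connection. After twisting by a suitable rank one $p$-adic
local system, $\omega$ lifts to a crystalline class $t$. The obstruction to
extending a lifting of $(X,D,\omega)$ is a Bockstein of its crystalline
period, and lies in the penultimate step of the Hodge filtration. We keep
the difference between the period and $t$ inside $p^2$ times a complement
to that step, which forces the Bockstein to vanish. An arbitrary lifting
over $W_m$ provides a complement modulo $p^{m-1}$, and this is exactly
enough to build a new lifting, starting again from $W_2$, over $W_{m+1}$.

The closest earlier result is that of Takamatsu \cite{ta}: a
quasi-$F$-split strict Calabi--Yau variety of dimension $n$ lifts over $W$
if $p$ is odd and $p\ge n-1$, with no hypothesis on crystalline torsion.
For such varieties that result is stronger than ours. Before it, Brantner
and Taelman \cite{bt} lifted Calabi--Yau varieties under hypotheses of
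torsion-freeness together with Hodge--de Rham degeneration or ordinarity,
and Achinger and Zdanowicz \cite{az} developed the theory modulo $p^2$.
What is new here is that $K_X$ need not be trivial: the boundary may have
arbitrary coefficients, and the groups $H^i(X,\cO_X)$ are unrestricted.

Several of the tools are standard. Controlling deformations by the
crystalline class of a volume form is a form of the
Bogomolov--Tian--Todorov argument; see \cite{esb}, \cite{bt} and, for
periods of forms, \cite{btt}. The divided Frobenius and its use for
degeneration come from Mazur and Berthelot--Ogus \cite{bo},
Fontaine--Messing \cite{fm}, Kato \cite{ka} and Deligne--Illusie \cite{di}.
The Cartier isomorphism with fractional residues is found in the work of
Esnault--Viehweg \cite{ev} and Hara \cite{ha}.

\subsection*{A word on the hypotheses}

We do not settle the lifting problem for all Frobenius split varieties.
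The inequality $n<p$ is needed to divide Frobenius by $p^n$ on the $n$th
divided power of the crystalline ideal. The snc hypothesis cannot be
removed by resolving singularities, since a splitting may acquire poles on
a blowup. We do not know whether either hypothesis is necessary.

\subsection{Review of Frobenius splittings}\label{review}

Let $X$ be a smooth variety of dimension $n$, and let $q=p^e$.

\begin{defn}
A {\bf splitting} of level $q$ is an additive map $\sigma:\cO_X\to\cO_X$
such that $\sigma(f^qg)=f\sigma(g)$ and $\sigma(1)=1$. We say that $X$ is
{\bf Frobenius split} if it has a splitting of some, or equivalently of
every, level.
\end{defn}

A splitting extends uniquely to the \'etale site. By duality
(see \S 1.3 of \cite{bk}), additive maps satisfying the first condition
correspond to sections of $\omega_X^{1-q}$. If $\eta$ is a non-zero
rational $n$-form and the section is $h\eta^{1-q}$, then
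\begin{equation}\label{eq:duality}
\sigma(f)\,\eta=C^e(fh\eta),
\end{equation}
where $C$ is the Cartier operator. We write $\divi\sigma$ for the divisor
of this section. Its multiplicities are at most $q-1$: along a prime
divisor of multiplicity at least $q$, every $\sigma(f)$ would vanish.

From now on we fix $X$, $D=\sum_{j=1}^rD_j$ and a splitting $\sigma$ of
level $q=p^e$ as in Theorem \ref{main}. The theorem is trivial for
$n\le 1$, so we assume that $n\geq2$, and hence that $p\geq 3$. All sheaves
are taken on the small \'etale site of $X$, which we identify with that of
any nilpotent thickening.

\section{Twisted crystalline complexes}

We describe the crystalline cohomology that we need by explicit complexes.
The main results of this section are a comparison which requires only a
truncated lifting, Proposition \ref{prop:compare} (iii), and the
construction of the class $t$, Proposition \ref{prop:class}.

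\subsection{Definitions}

Define $\lambda_j\in[0,1]$ by
$\divi\sigma=(q-1)\sum_j(1-\lambda_j)D_j$. For $i\geq 0$, let
$\lambda_j^{(i)}$ be the fractional part of $p^i\lambda_j$ if
$\lambda_j<1$, and let $\lambda_j^{(i)}=1$ if $\lambda_j=1$. These numbers
lie in $\ZZ_{(p)}$, depend only on $i$ modulo $e$, and satisfy
\begin{equation}\label{eq:digits}
p\lambda_j^{(i)}-\lambda_j^{(i+1)}\in\{0,1,\dots,p-1\}.
\end{equation}

Following Olsson \cite{ol}, we encode the logarithmic data by a map to a
stack.

\begin{defn}
Let $\cS$ be the stack over $W$ classifying line bundles
$L,M_1,\dots,M_r$, sections $s_j$ of $M_j$, and a generator of
$L^{q-1}\otimes\bigotimes_jM_j^{(q-1)\lambda_j}$. Raising all the data to
the $p$th power defines a lifting $\phi_{\cS}$ of Frobenius.
\end{defn}

Thus $\cS$ is a $\mu_{q-1}$-gerbe, and in particular is \'etale, over
$[\mathbb A^1/\GG_m]^r$. A scheme $U$ smooth over $\cS\otimes W_l$ is a
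smooth $W_l$-scheme with a relative snc divisor $\sum_j\{s_j=0\}$ and a
root $L$. For such a scheme, {\it $\Omega^\bullet_U$ always denotes the
logarithmic de Rham complex}, and $T_U$ is the dual of $\Omega^1_U$.
Smoothness over $\cS$ means that $\cS$-morphisms to $U$ extend locally
across square-zero thickenings. Two extensions differ by a logarithmic
derivation.

We regard $X$ as a smooth $\cS\otimes k$-scheme by taking
$M_j=\cO_X(D_j)$, $L=\omega_X(D)^{-1}$, and the generator given by
$\sigma$. Liftings of $(X,D)$ over $W_l$ are then the same as smooth
liftings $X_l$ of $X$ over $\cS\otimes W_l$. We write $\omega$ for the
tautological generator of $L\otimes\Omega^n_X$. Contraction gives an
isomorphism
\begin{equation}\label{eq:contract}
T_X\longrightarrow L\otimes\Omega_X^{n-1},\qquad v\mapsto\iota_v\omega.
\end{equation}

\begin{notn}
Put $L_i=L^{p^i}\otimes\bigotimes_jM_j^{p^i\lambda_j-\lambda_j^{(i)}}$, a
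line bundle on $\cS$. Then $L_e\cong L_0=L$ canonically, so we take
$i\in\ZZ/e$. By \eqref{eq:digits}, the $s_j$ give maps
$\phi_{\cS}^*L_i=L_i^p\to L_{i+1}$.

On a smooth $\cS$-scheme, trivialize $M_j$ locally, so that $s_j$ becomes a
function $x_j$. \'Etale locally, $L$ has a generator $x^\lambda$ whose
$(q-1)$st power is the given generator, and this yields a generator
$x^{\lambda^{(i)}}$ of $L_i$. The rule
$$d\,x^{\lambda^{(i)}}=x^{\lambda^{(i)}}\sum_j\lambda_j^{(i)}\dlog x_j$$
defines an integrable connection which does not depend on these choices.
We write $L_i\Omega^\bullet$ for $L_i\otimes\Omega^\bullet$.
\end{notn}

\begin{defn}
A {\bf frame} of a lifting $X_l$ is a separated $W$-scheme $P$, smooth over
$\cS$, together with a lifting $\phi$ of Frobenius over $\phi_{\cS}$ and an
$\cS$-immersion $X_l\to P$.
\end{defn}

A frame of $X_l$ is also a frame of $X=X_1$. If $P$ and $P'$ are frames of
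the same lifting, so is $P\times_{\cS}P'$.

\begin{lem}
Every lifting $X_l$ has a frame.
\end{lem}

\begin{proof}
A suitable $p$-power of an ample line bundle on $X$ lifts, so $X_l$ is
projective over $W_l$. Write $L$ and the $M_j$ as differences of very ample
line bundles. This embeds $X_l$ in a product $P_0$ of projective spaces
over $W$ to which these line bundles extend. The extensions define a smooth
morphism $P_0\to B\GG_m^{r+1}$, and we take
$P=P_0\times_{B\GG_m^{r+1}}\cS$. The $p$th power map on homogeneous
coordinates and $\phi_{\cS}$ together define $\phi$.
\end{proof}

\begin{defn}
Given a frame $P$, let $\cR$ be the $p$-completed divided power envelope of
$X$ in $P$, compatible with the divided powers on $p$. Let
$\cI=\ker(\cR\to\cO_X)$. We define complexes $\cN_i\subseteq\cK_i$ by
$$\cK_i^a=\cR\otimes L_i\Omega_P^a,\qquad \cN_i^a=\cI^{[n-a]}\cK_i^a.$$
Here $\cI^{[b]}$ is the closure of the $b$th divided power of $\cI$, and is
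$\cR$ for $b\le0$.
\end{defn}

\subsection{Local structure}

Let $P$ be a frame of $X_l$. A {\bf chart} is a smooth affine $p$-adic
formal $\cS$-scheme $\cU$ lifting an \'etale open of $X_l$, with an
$\cS$-morphism $j:\cU\to P$ extending the given one. Charts exist locally.
Since $\cU$ is smooth over $\cS$, the formal completion of $P$ along $X$
locally retracts onto $\cU$ over $\cS$. It is then the product of $\cU$
with a formal polydisc, whose coordinates $y_1,\dots,y_c$ are equations for
$\cU$. So $\cR$ is locally the completed divided power algebra
$\cO_{\cU}\langle y\rangle$. In particular it has no $p$-torsion.

Let $\Theta_w$ be the part of weight $w$ of the de Rham complex of
$W\langle y\rangle$, where each $y_s$ and $dy_s$ has weight one. Then
$\cK_i$ is locally the completed direct sum of the pieces
$$\cK_i^{a,w}=L_i\Omega_{\cU}^a\otimes_W\Theta_w.$$
Let $\Fil^b\cK_i$ be the subcomplex given by the pieces with $a+w\geq b$.
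Its term of degree $s$ is $(y)^{[b-s]}\cK_i^s$, so it depends on the chart
but not on the retraction. Modulo $p^l$ it depends only on $X_l\to P$.

We have $v_p(p^c/c!)\geq p-1$ for $c\geq p$. Hence $(p)^{[b]}=(p^b)$ for
$b\leq p-1$, and since $n<p$,
\begin{equation}\label{eq:nygaard}
\cN_i=\sum_{c=0}^np^c\,\Fil^{n-c}\cK_i .
\end{equation}

\begin{lem}\label{lem:poincare}
Consider a subcomplex of $\cK_i$ or of $\cK_i/p^s$ which is a sum of
subcomplexes of the form $p^c\Fil^b$. Then $j^*$ is a homotopy equivalence
from this subcomplex onto its part with $w=0$.
\end{lem}

\begin{proof}
For $w>0$, the complex $\Theta_w$ is a bounded exact complex of finite free
$W$-modules, by the divided power Poincar\'e lemma. So it has a contracting
homotopy. The induced homotopy on $\cK_i$ preserves each $\cK_i^{a,w}$, and
therefore preserves the subcomplex.
\end{proof}

\begin{prop}\label{prop:compare}
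Let $P$ be a frame of $X_l$.
\begin{enumerate}
\item Restriction $\cK_i/p^l\to(L_i\Omega^\bullet_{X_l},d)$ is a
quasi-isomorphism.
\item If $P'$ is another frame of $X$, then pullback along
$P\times_{\cS}P'\to P$ is a quasi-isomorphism on $\cK_i/p^s$ and on
$\cN_i/p^s$, for every $s$.
\item If $l\ge 2$, there is a quasi-isomorphism
$\cN_i/p^{l-1}\to(L_i\Omega^\bullet_{X_{l-1}},pd)$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (i) is a case of the lemma. So is (ii), because a chart for the
product projects to a chart for $P$.

For (iii), choose a chart. By \eqref{eq:nygaard} and the lemma, the map
which is $p^{a-n}j^*$ in degree $a\le n$ is a homotopy equivalence
$\cN_i\to(L_i\Omega_{\cU}^\bullet,pd)$. We must show that its reduction
modulo $p^{l-1}$ does not depend on the chart. For $f\in\cI$, there is a
unique $\bar f\in\cO_{X_{l-1}}$ with $f|_{X_l}=p\bar f$. The sheaf
$\cN_i^a$ is topologically spanned by elements
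$\alpha\prod_s\gamma_{c_s}(f_s)$, where $\alpha\in\cK_i^a$, $f_s\in\cI$ and
$c=\sum_sc_s\geq n-a$. The image of such an element modulo $p^{l-1}$ is
$$\frac{p^{\,c-(n-a)}}{\prod_sc_s!}\;\alpha|_{X_{l-1}}
\prod_s\bar f_s^{\,c_s}.$$
The constant lies in $\ZZ_p$. This is clear if all $c_s<p$, and otherwise
some factor $p^{c_s}/c_s!$ has valuation at least $p-1\geq n$. The formula
does not involve the chart, as required.
\end{proof}

We use (ii) to identify the cohomology of the complexes attached to
different frames. Triple products show that these identifications are
transitive.

\subsection{The divided Frobenius}

We have $\phi(\cI)\subseteq p\cR$, hence $\phi(\cI^{[b]})\subseteq p^b\cR$
for $b\le p-1$. Also $\phi$ is divisible by $p^a$ on $\Omega_P^a$. We
therefore obtain Frobenius-semilinear maps of complexes
$$\Phi=p^{-n}\phi:\cN_i\longrightarrow\cK_{i+1},$$
compatible with the pullbacks of Proposition \ref{prop:compare} (ii).

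\begin{prop}\label{prop:frobenius}
The map $\Phi$ is a quasi-isomorphism modulo every power of $p$.
Restriction identifies $\mathcal H^n(\cN_i/p)$ with $L_i\Omega^n_X$. If we
denote by $C$ the composite
$$L_{i+1}\Omega_X^n\longrightarrow\mathcal H^n(\cK_{i+1}/p)
\xrightarrow{\ \Phi^{-1}\ }L_i\Omega_X^n,$$
then $C^e(f\omega)=\sigma(f)\,\omega$ for all $f\in\cO_X$.
\end{prop}

\begin{proof}
It suffices to work locally and modulo $p$. Choose a formal lifting $\cU$
with \'etale coordinates $x_1,\dots,x_n$, each of which is either an
equation of a component of the divisor or a unit. Extend the vectors
$\lambda^{(i)}$ by zero on the unit coordinates, and give $\cU$ the
Frobenius lifting $x_s\mapsto x_s^p$. The proof of Proposition
\ref{prop:compare} (ii) applies to both projections of $P\times_{\cS}\cU$,
so we may replace $P$ by $\cU$.

Now $\cN_i=p^{n-\bullet}L_i\Omega_{\cU}^\bullet$, so $\cN_i/p$ is
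$L_i\Omega^\bullet_X$ with zero differential, and $\Phi$ becomes
$$f\,x^{\lambda^{(i)}}\dlog x_I\longmapsto
f^p\,x^{p\lambda^{(i)}}\dlog x_I.$$
The target is the direct sum, over $c\in\{0,\dots,p-1\}^n$, of the
subcomplexes spanned over $\cO_X^p$ by the forms
$x^{\lambda^{(i+1)}+c}\dlog x_I$. On such a summand the differential is
exterior product with $\sum_s(\lambda^{(i+1)}_s+c_s)\dlog x_s$. The summand
is thus acyclic unless $\lambda^{(i+1)}+c\equiv0$ modulo $p$. By
\eqref{eq:digits}, this happens exactly when
$\lambda^{(i+1)}+c=p\lambda^{(i)}$, which proves the first two assertions.

The formula also shows that $C$ is the usual Cartier operator on forms with
coefficients in the Kummer extension defined by $L$. In the notation of
\eqref{eq:duality}, $\omega$ is the form $u\eta$ with $u^{1-q}=h$. Hence
\[C^e(f\omega)=C^e(u^qfh\eta)=u\,C^e(fh\eta)=\sigma(f)\,\omega.\qedhere\]
\end{proof}

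\subsection{The class of a splitting}

Let $W(\FF_q)$ act on $\cK_i$, on $\cN_i$ and on $L_i\Omega^\bullet$
through the $i$th power of its Frobenius automorphism. Then $\Phi$ is
$W(\FF_q)$-linear. Tensor products with local systems are taken over
$W(\FF_q)$.

\begin{prop}\label{prop:class}
There is a compatible system $\LL=(\LL_l)$ of rank one local systems of
$W_l(\FF_q)$-modules on $X$, with $\LL_1=\FF_q$, and there is a compatible
system of classes
$$t_l\in H^n(X,\LL\otimes\cN_0/p^l),$$
such that $t_1$ restricts to $\omega\in H^0(X,L\Omega^n_X)$.
\end{prop}

\begin{proof}
Let $\iota:\cN_i\to\cK_i$ be the inclusion, and let $\cZ$ be the mapping
fiber of
$$\iota-\Phi:\bigoplus_{i\in\ZZ/e}\cN_i\longrightarrow
\bigoplus_{i\in\ZZ/e}\cK_i .$$
This is a syntomic complex in the sense of \cite{fm}, \cite{ka}. It
consists of $W(\FF_q)$-modules without $p$-torsion.

Modulo $p$, the map $\iota$ is zero on cohomology sheaves of degree less
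than $n$, so $\iota-\Phi$ is bijective there. In degree $n$, composing with
$\Phi^{-1}$ identifies it with $C-1$ on $\bigoplus_iL_i\Omega^n_X$. This
has the same kernel and cokernel as $C^e-1$ on $L\Omega^n_X$, and by
Proposition \ref{prop:frobenius} the latter is $\sigma-1$ on $\cO_X$. Write
$F(f)=f^q$. Then
$$\sigma-1=\sigma\circ(1-F)$$
is surjective. So $\cZ/p^l$ has a single cohomology sheaf $\nu_l$, in
degree $n$. We have $\nu_1=\ker(\sigma-1)$, and exact sequences
$0\to\nu_1\to\nu_{l+1}\to\nu_l\to0$.

Consider the map of exact sequences
$$\begin{array}{ccccccccc}
0&\to&\FF_q&\to&\cO_X&\xrightarrow{\,1-F\,}&\cO_X&\to&0\\
&&\downarrow&&\|&&\ \downarrow{\scriptstyle\sigma}&&\\
0&\to&\nu_1&\to&\cO_X&\xrightarrow{\,\sigma-1\,}&\cO_X&\to&0.
\end{array}$$
On the finite-dimensional space $H^a(X,\cO_X)$ the map $\sigma$ is
semilinear and surjective, hence bijective. It follows that
$H^a(X,\nu_1/\FF_q)=0$ for all $a$.

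We now construct compatible subsheaves of modules $\Lambda_l\subseteq\nu_l$,
each generated locally by a section lifting $1\in\nu_1$. Such a subsheaf is
locally free of rank one over $W_l(\FF_q)$. Start with $\Lambda_1=\FF_q$.
Given $\Lambda_l$, the local choices of $\Lambda_{l+1}$ form a torsor under
$\nu_1/\FF_q$, so a global choice exists. Let $\LL_l$ be the dual of
$\Lambda_l$. The inclusion of $\Lambda_l$ is an element of
$$H^0(X,\LL_l\otimes\nu_l)=H^n(X,\LL\otimes\cZ/p^l),$$
and we let $t_l$ be its image under the projection $\cZ\to\cN_0$.
\end{proof}

\begin{notn}
We fix $\LL$ and the $t_l$. On a lifting $X_l$, put
$E_i=\LL\otimes L_i$, a line bundle with logarithmic connection, and
$E=E_0$. On $X$ itself, $E=L$. Put
$$K_i=R\varprojlim_lR\Gamma(X,\LL\otimes\cK_i/p^l),\qquad K=K_0.$$
The complex $K_i$ is derived $p$-complete, and its derived reduction
$K_i/p^l$ is $R\Gamma(X,\LL\otimes\cK_i/p^l)$. By Proposition
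\ref{prop:compare} (i), any lifting $X_l$ gives an isomorphism
\begin{equation}\label{eq:crys-dr}
K_i/p^l\cong R\Gamma(X_l,E_i\Omega^\bullet_{X_l}).
\end{equation}
The case $l=1$ shows that $K_i$ is a perfect complex of $W$-modules. We
also write $t_l$ for the image of $t_l$ in $H^n(K/p^l)$.
\end{notn}

\section{Periods and liftings}

We next show how to build liftings from cohomology classes, and how to
split the Hodge filtration using a truncated lifting. The main theorem
follows by combining the two.

\subsection{Liftings with prescribed periods}

\begin{defn}
An {\bf oriented lifting} over $W_l$ is a lifting $X_l$ together with a
section $\omega_l$ of $E\Omega^n_{X_l}$ lifting $\omega$. Its {\bf period}
$[\omega_l]\in H^n(K/p^l)$ is the de Rham class of $\omega_l$, transported
by \eqref{eq:crys-dr}.
\end{defn}

Fix an oriented lifting $(X_l,\omega_l)$, with $l\geq1$, and a frame $P$ of
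$X_l$. Define locally
$$\cF=\Fil^n+p^l\Fil^{n-1}\subseteq\LL\otimes\cK_0/p^{l+1}.$$
This does not depend on the chart. Indeed, another chart has equations of
the form $y_s+p^lg_s$. Since $p\geq3$, we have $\gamma_c(p^lg)\equiv0$
modulo $p^{l+1}$ for $c\geq2$, and so
\begin{equation}\label{eq:taylor}
\gamma_c(y+p^lg)\equiv\gamma_c(y)+p^lg\,\gamma_{c-1}(y)\pmod{p^{l+1}}.
\end{equation}
There is an exact sequence
$$0\to\Fil^{n-1}(\cK_0/p)\xrightarrow{\,p^l\,}\cF\to
\Fil^n(\LL\otimes\cK_0/p^l)\to0.$$
By Lemma \ref{lem:poincare}, it gives an exact sequence
\begin{equation}\label{eq:les}
H^n(X,L\Omega_X^{\geq n-1})\to H^n(X,\cF)\to H^0(X_l,E\Omega^n_{X_l})
\xrightarrow{\ \delta\ }H^{n+1}(X,L\Omega_X^{\geq n-1}).
\end{equation}
The inclusion of $\cF$ maps this to the Bockstein sequence
\begin{equation}\label{eq:bockstein}
H^n(K/p)\xrightarrow{\,p^l\,}H^n(K/p^{l+1})\to H^n(K/p^l)
\xrightarrow{\ \beta\ }H^{n+1}(K/p).
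\end{equation}

\begin{prop}\label{prop:period}
Suppose that $\tau\in H^n(X,\cF)$ maps to $\omega_l$. Then
$(X_l,\omega_l)$ extends to an oriented lifting over $W_{l+1}$ whose period
is the image of $\tau$.
\end{prop}

\begin{proof}
Let $U$ be a local lifting of $X_l$ over $W_{l+1}$, and let $j:U\to P$
extend the given immersion. By Lemma \ref{lem:poincare}, $j^*$ is a
quasi-isomorphism from $\cF$ to the complex
$$\cF_U=\bigl[\,p^lE\Omega_U^{n-1}\to E\Omega^n_U\,\bigr],$$
placed in degrees $n-1$ and $n$. In particular $\cF$ is exact in all other
degrees. Hence $\tau$ is represented by a torsor $\cT$ under
$\cF^{n-1}/d\cF^{n-2}$, together with a map $\zeta$ from $\cT$ to the
closed sections of $\cF^n$ such that $\zeta(a')-\zeta(a)=d(a'-a)$.

Any other extension $j':U\to P$ is of the form $j+p^l\theta$, with $\theta$
a section of $T_P|_X$. Put $h_\theta(\alpha)=p^l(\iota_\theta\alpha)|_X$.
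Cartan's formula
$$j'^*-j^*=dh_\theta+h_\theta d$$
holds on the divided power envelope, by \eqref{eq:taylor}. Sections of
$\cF^{n-1}$ have coefficients in $\cI$, so $h_\theta$ kills them. Thus
\begin{equation}\label{eq:cartan}
j'^*\alpha-j^*\alpha=h_\theta(d\alpha)\ \text{ for }\alpha\in\cF^{n-1},
\qquad
j'^*\zeta(a)-j^*\zeta(a)=d\,h_\theta\zeta(a).
\end{equation}

We construct the lifting by gluing. Consider local triples $(U,j,a)$, with
$U$ and $j$ as above and $a$ a section of $\cT$. Each carries the form
$j^*\zeta(a)$, which lifts $\omega_l$. Given two triples and an isomorphism
of liftings $g:U\to U'$, write $j'\circ g=j+p^l\theta$, and put
$$\epsilon(g)=j^*(a'-a)+h_\theta\zeta(a')\ \in\
p^lE\Omega_U^{n-1}=L\Omega_X^{n-1}.$$
The second identity of \eqref{eq:cartan} gives
\begin{equation}\label{eq:forms-match}
g^*j'^*\zeta(a')-j^*\zeta(a)=d\,\epsilon(g).
\end{equation}
The first shows that $\epsilon$ is additive under composition. To see this,
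identify three liftings by the given isomorphisms, and write
$j'=j+p^l\theta$ and $j''=j'+p^l\theta'$. Then
\begin{multline*}
j^*(a'-a)+h_\theta\zeta(a')+j'^*(a''-a')+h_{\theta'}\zeta(a'')\\
=j^*(a''-a)+h_\theta\zeta(a')+h_\theta\bigl(\zeta(a'')-\zeta(a')\bigr)
+h_{\theta'}\zeta(a'')\\
=j^*(a''-a)+h_{\theta+\theta'}\zeta(a'').
\end{multline*}

The isomorphisms $g$ form a torsor under $T_X$, and changing $g$ by $v$
changes $\epsilon(g)$ by $\iota_v\omega$. By \eqref{eq:contract}, there is
a unique $g$ with $\epsilon(g)=0$. These isomorphisms satisfy the cocycle
condition, by additivity, and they respect the forms, by
\eqref{eq:forms-match}. So the triples glue to an oriented lifting
$(X_{l+1},\omega_{l+1})$.

It remains to compute the period. Let $P'$ be a frame of $X_{l+1}$. Both
projections of $P\times_{\cS}P'$ induce quasi-isomorphisms on the complexes
$\cF$, and the construction above commutes with pullback along them. We
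may therefore replace $P$ by $P'$, and assume that there is a global
extension $j:X_{l+1}\to P$. For a local section $a$ of $\cT$, the triple
$(X_{l+1},j,a)$ is identified with the glued lifting by a local
automorphism $1+p^lv_a$ of $X_{l+1}$. By construction,
$$j^*(a'-a)=p^l\iota_{v_{a'}-v_a}\omega,\qquad
j^*\zeta(a)=\omega_{l+1}+d(p^l\iota_{v_a}\omega).$$
These equations say that $j^*\tau$ is the class of $\omega_{l+1}$ in
$H^n(X,\cF_{X_{l+1}})$. Mapping to de Rham cohomology gives the assertion.
\end{proof}

\begin{prop}\label{prop:start}
There is an oriented lifting over $W_2$ with period $t_2$.
\end{prop}

\begin{proof}
Take $l=1$ above. By \eqref{eq:nygaard}, the map
$\LL\otimes\cN_0/p^2\to\LL\otimes\cK_0/p^2$ factors through $\cF$. So $t_2$
defines a class in $H^n(X,\cF)$ which maps to $\omega$, and Proposition
\ref{prop:period} applies.
\end{proof}

\subsection{Splitting the Hodge filtration}

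Represent $K$ by a {\bf minimal} complex, that is, a bounded complex of
finite free $W$-modules whose differential $\partial$ is divisible by $p$.
Then $H^a(K/p)=K^a/p$.

\begin{prop}\label{prop:split}
Suppose that $(X,D)$ has a lifting over $W_m$, with $m\geq2$. Then there is
a decomposition of graded $W$-modules $K=K'\oplus K''$ such that:
\begin{enumerate}
\item for every $a$, the map $H^a(X,L\Omega_X^{\geq n-1})\to K^a/p$ is
injective, with image $K'^a/p$;
\item the component $K''\to K'$ of $\partial$ is divisible by $p^{m-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X_m$ be the lifting. Introduce a variable $z$ of weight $-1$, and give
$\Omega^a$ weight $a$. Then
$$R\Gamma\bigl(X_{m-1},(E_i\Omega^\bullet_{X_{m-1}}[z],\,zd)\bigr)$$
is a perfect complex of graded $W_{m-1}[z]$-modules, being an iterated
extension of shifts of the complexes $R\Gamma(X_{m-1},E_i\Omega^a)[z]$.
Represent it by a bounded complex $A_i[z]$, where $A_i$ is a finite free
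$W_{m-1}$-module graded by degree and by weight. The differential has the
form $\partial(z)=\sum_{c\geq0}z^c\partial_c$, with $\partial_c$ raising
the weight by $c$.

The complex $(A_i,\partial(1))$ computes de Rham cohomology, and its
subcomplex of weights at least $b$ computes the cohomology of
$E_i\Omega^{\geq b}$. So $(A_i,\partial(1))\simeq K_i/p^{m-1}$ by
\eqref{eq:crys-dr}. The complex $(A_i,\partial(p))$ computes the cohomology
of $(E_i\Omega^\bullet_{X_{m-1}},pd)$. By Propositions \ref{prop:compare}
(iii) and \ref{prop:frobenius}, it is therefore quasi-isomorphic to a
Frobenius twist of $K_{i+1}/p^{m-1}$.

A perfect complex over $W$ is a direct sum of shifts of $W$ and of
complexes $W\xrightarrow{p^c}W$. It is thus isomorphic to its Frobenius
twists. For $A=\bigoplus_{i\in\ZZ/e}A_i$, we conclude that
$$(A,\partial(1))\simeq(A,\partial(p)).$$
By Lemma \ref{lem:filtered}, there is a map of complexes
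$(A,\partial(1))\to(A,\partial_0)$ which is the identity plus terms raising
the weight. Its component $A_0\to A_0$ has the same properties, and in
particular is an isomorphism preserving the filtration. It follows that
$$R\Gamma(X_{m-1},E\Omega_{X_{m-1}}^{\geq n-1})\longrightarrow K/p^{m-1}$$
is the inclusion of a direct summand in the derived category.

Represent this summand and a complement by minimal complexes. A homotopy
equivalence between minimal complexes is an isomorphism, so $K/p^{m-1}$ is
their direct sum as a complex. Any lifting of this decomposition to the
graded free module $K$ satisfies (i) and (ii).
\end{proof}

\subsection{Proof of the main theorem}

The following is the inductive step.

\begin{prop}\label{prop:step}
If $(X,D)$ has a lifting over $W_m$, with $m\geq2$, then it has a lifting
over $W_{m+1}$.
\end{prop}

\begin{proof}
Choose $K=K'\oplus K''$ as in Proposition \ref{prop:split}. Choose
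$t\in K^n$ representing $t_{m+1}$, so that $\partial t\equiv0$ modulo
$p^{m+1}$. We claim that for $2\leq l\leq m+1$ there is an oriented lifting
$(X_l,\omega_l)$ whose period is represented by an element
$$c=t+p^2b,\qquad b\in K''^{\,n}.$$
For $l=2$ this is Proposition \ref{prop:start}. Suppose that the claim
holds for some $l\leq m$.

The Bockstein $\beta[\omega_l]$ is the reduction modulo $p$ of
$p^{-l}\partial c$. By Proposition \ref{prop:split} (ii), the
$K'$-component of $\partial c=\partial t+p^2\partial b$ is divisible by
$p^{m+1}$. Hence $\beta[\omega_l]$ lies in $K''/p$. On the other hand,
comparing \eqref{eq:les} with \eqref{eq:bockstein} shows that it is the
image of $\delta\omega_l$, so it lies in $K'/p$. Thus it is zero, and the
injectivity in Proposition \ref{prop:split} (i) gives $\delta\omega_l=0$.

We may therefore choose $\tau\in H^n(X,\cF)$ mapping to $\omega_l$. Its
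image in $H^n(K/p^{l+1})$ lifts the class of $c$, so after subtracting a
boundary it is represented by
$$c+p^l(u'+u''),\qquad u'\in K'^{\,n},\quad u''\in K''^{\,n}.$$
The reduction of $u'$ comes from $H^n(X,L\Omega_X^{\geq n-1})$. By
\eqref{eq:les} we can subtract this class from $\tau$, and so assume that
$u'=0$. Proposition \ref{prop:period} now gives an oriented lifting over
$W_{l+1}$ whose period is represented by $t+p^2(b+p^{l-2}u'')$. This proves
the claim, and the case $l=m+1$ proves the proposition.
\end{proof}

\begin{rem}
The lifting produced in the proof need not extend the given one, which
serves only to choose the complement $K''$. For this reason we pass to the
limit by means of Greenberg's theorem.
\end{rem}

We can now prove Theorem \ref{main}, which we restate.

\begin{thm*}
Let $X$ be a smooth projective variety of dimension $n<p$ over $k$, and let
$D$ be an snc divisor on $X$. Suppose that $X$ has a splitting $\sigma$
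such that the support of $\divi\sigma$ is contained in $D$. Then $(X,D)$
has a projective lifting over $W$. It can be chosen so that any prescribed
finite set of line bundles on $X$ lifts as well.
\end{thm*}

\begin{proof}[Proof of Theorem \ref{main}]
By Bertini's theorem, adding general very ample divisors to $D$ preserves
the hypotheses. We may thus assume that each prescribed line bundle is
associated with a difference of two components of $D$. We may also assume
that some component $H$ is very ample with $H^a(X,\cO_X(H))=0$ for $a>0$.
It then suffices to lift $(X,D)$ projectively.

Embed $X$ in $\PP^s_k$ by $|H|$. Let $\mathcal H$ be the Hilbert scheme
over $W$ parametrizing a closed subscheme of $\PP^s$ together with $r$
closed subschemes of it, with the Hilbert polynomials of $X$ and of the
$D_j$. It is of finite type over $W$, and $(X,D)$ defines a point
$h\in\mathcal H(k)$.

By Propositions \ref{prop:start} and \ref{prop:step}, the pair $(X,D)$ has
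a lifting over $W_m$ for every $m$. Such a lifting includes a lifting of
$H$, and all sections of $\cO_X(H)$ lift to it by the vanishing of
$H^1(X,\cO_X(H))$. So $h$ lifts to $\mathcal H(W_m)$ for every $m$. Theorem
\ref{thm:greenberg}, applied to an affine neighborhood of $h$, shows that
$h$ lifts to $\mathcal H(W)$. We obtain a flat projective $W$-scheme with
flat closed subschemes lifting the $D_j$. The scheme is smooth, and the
subschemes form a relative snc divisor, because these conditions are open
and hold on the special fiber.
\end{proof}

\subsection{Special cases and examples}

\begin{proof}[Proof of Theorem \ref{main-cases}]
For (i), let $\eta$ be a generator of $\omega_X(D)$. The Cartier operator
preserves this sheaf, so $\sigma(f)=C(f\eta)/\eta$ defines a map
$\cO_X\to\cO_X$. By \eqref{eq:duality}, it corresponds to the section
$\eta^{1-p}$ of $\omega_X^{1-p}$, whose divisor is $(p-1)D$. The function
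$\sigma(1)$ is constant. The iterated residue of $\eta$ along $Z$ generates
$\omega_Z$, and residues commute with the Cartier operator. Since the
Cartier operator on $H^0(Z,\omega_Z)$ is dual to Frobenius on
$H^{\dim Z}(Z,\cO_Z)$, the hypothesis gives $\sigma(1)\neq0$. A scalar
multiple of $\sigma$ is then a splitting, and Theorem \ref{main} applies.

For (ii), the conditions that $\sigma(1)\neq0$ and that $\divi\sigma$ be
smooth define non-empty open subsets of $H^0(X,\omega_X^{1-p^e})$. A point
of their intersection gives, after scaling, a splitting with smooth
divisor.

For (iii), choose an ample line bundle $B$ on $Y$ with $H^1(Y,B^a)=0$ for
all $a\geq1$. Then $H^1(X,f^*B^a)=0$ for all $a\ge 1$. By Theorem
\ref{main}, there is a projective lifting $\mathcal X$ of $X$ carrying a
lifting $\mathcal B$ of $f^*B$. The ring
$R=\bigoplus_{a\geq0}H^0(\mathcal X,\mathcal B^a)$ is flat over $W$, and
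$R/p$ is the section ring of $B$. By Nakayama's lemma in each degree, $R$
is finitely generated. So $\Proj R$ is the required lifting.
\end{proof}

\begin{ex}
If $X$ is Frobenius split and $K_X$ is numerically trivial, then the
divisor of any splitting is zero. So when $n<p$, the pair $(X,D)$ lifts
projectively over $W$ for {\it every} snc divisor $D$, with no positivity
assumption on its components.
\end{ex}

\begin{ex}
Let $X$ be as in Theorem \ref{main}, and let $B$ be ample on $X$. The
splitting embeds $H^1(X,B^a)$ in $H^1(X,B^{aq^s})$ for every $s$, so this
group vanishes for $a\geq1$. The proof of (iii) above therefore shows that
the $F$-pure ring $\bigoplus_{a\ge0}H^0(X,B^a)$ has a flat graded lifting
over $W$.
\end{ex}

\appendix
\section{Two auxiliary results}

The first result is a piece of linear algebra. Its proof uses the
comparison of lengths that underlies Miyata's splitting criterion
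\cite{mi}.

\begin{alem}\label{lem:filtered}
Let $A$ be a finite free $W_m$-module, graded by degree and by weight. Let
$\partial(z)=\sum_{c\geq0}z^c\partial_c$ be a differential on $A[z]$, where
$\partial_c$ raises the degree by one and the weight by $c$. Suppose that
$(A,\partial(1))$ and $(A,\partial(p))$ are quasi-isomorphic. Then there is
a map of complexes $g:(A,\partial(1))\to(A,\partial_0)$ of the form
$g=1+\sum_{c\geq1}g_c$, with $g_c$ raising the weight by $c$.
\end{alem}

\begin{proof}
Conjugating $\partial(z)$ by an automorphism $1+\sum_{c\geq1}z^cg_c$
preserves the hypothesis and does not change $\partial_0$. We show by
induction on $s\le m$ that after such a conjugation $\partial_c\equiv0$
modulo $p^s$ for all $c\geq1$. The case $s=0$ is vacuous.

Suppose that this holds for $s-1$, and reduce everything modulo $p^s$. Then
$\partial(p)=\partial_0$, so $(A,\partial(1))$ is homotopy equivalent to
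$(A,\partial_0)$. The complex
$$\Hom_{W_s}\bigl((A,\partial(1)),(A,\partial_0)\bigr)$$
is filtered by weight, and its associated graded complex is the
endomorphism complex of $(A,\partial_0)$. These two complexes are homotopy
equivalent, so their cohomology groups have the same finite length. The
spectral sequence of the filtration therefore degenerates.

In particular, the class of the identity lifts to a cycle of degree zero
whose components have non-negative weight. After subtracting a boundary,
its component of weight zero is the identity. This cycle conjugates
$\partial(1)$ to $\partial_0$ modulo $p^s$. Lifting its components of
positive weight to $W_m$ completes the induction.
\end{proof}

The second is a special case of Theorem 1 of \cite{gr}.

\begin{athm}[Greenberg]\label{thm:greenberg}
Let $V$ be an affine scheme of finite type over $W$. There is an integer
$m$ such that every point of $V(k)$ which lifts to $V(W_m)$ lifts to
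$V(W)$.
\end{athm}

\begin{thebibliography}{99}

\bibitem{az}
P.~Achinger and M.~Zdanowicz, \emph{Serre--Tate theory for Calabi--Yau
varieties}, J. Reine Angew. Math. \textbf{780} (2021), 139--196.

\bibitem{bbkw}
F.~Bernasconi, I.~Brivio, T.~Kawakami, and J.~Witaszek, \emph{Lifting
globally $F$-split surfaces to characteristic zero}, J. Reine Angew. Math.
\textbf{816} (2024).

\bibitem{bo}
P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton
University Press, 1978.

\bibitem{btt}
\emph{Bogomolov--Tian--Todorov theorems via crystalline periods of
differential forms}, preprint, arXiv:2612.50199.

\bibitem{bt}
L.~Brantner and L.~Taelman, \emph{Deformations and lifts of Calabi--Yau
varieties in characteristic $p$}, preprint, 2024.

\bibitem{bk}
M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and
representation theory}, Progress in Mathematics, vol.~231, Birkh\"auser,
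2005.

\bibitem{di}
P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et
d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987),
247--270.

\bibitem{esb}
T.~Ekedahl and N.~I.~Shepherd-Barron, \emph{Tangent lifting of deformations
in mixed characteristic}, J. Algebra \textbf{291} (2005), 108--128.

\bibitem{ev}
H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV
Seminar, vol.~20, Birkh\"auser, 1992.

\bibitem{fm}
J.-M.~Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale
cohomology}, Contemp. Math. \textbf{67} (1987), 179--207.

\bibitem{gr}
M.~J.~Greenberg, \emph{Rational points in Henselian discrete valuation
rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

\bibitem{ha}
N.~Hara, \emph{A characterization of rational singularities in terms of
injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998),
981--996.

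\bibitem{ka}
K.~Kato, \emph{On $p$-adic vanishing cycles (application of ideas of
Fontaine--Messing)}, Adv. Stud. Pure Math. \textbf{10} (1987), 207--251.

\bibitem{mi}
T.~Miyata, \emph{Note on direct summands of modules}, J. Math. Kyoto Univ.
\textbf{7} (1967), 65--69.

\bibitem{ol}
M.~Olsson, \emph{Logarithmic geometry and algebraic stacks}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{36} (2003), 747--791.

\bibitem{ta}
T.~Takamatsu, \emph{On the Witt liftability of quasi-$F$-split Calabi--Yau
varieties}, preprint, arXiv:2610.38427.

\bibitem{zd}
M.~Zdanowicz, \emph{Liftability of singularities and their Frobenius
morphism modulo $p^2$}, Int. Math. Res. Not. (2018), no.~14, 4513--4577.

\end{thebibliography}
\end{document}
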